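\documentclass[a4paper,reqno,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S^{d-1}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
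\newcommand{\tl}{\mathfrak t}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}

\title{Failure of asymptotic completeness\\ at the critical decay rate $\sqrt3-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For three quantum particles with arbitrary masses in two or more dimensions, we construct smooth pair potentials with the critical decay rate $\mu=\sqrt3-1$ for which asymptotic completeness fails. The strict inequality $\mu>\sqrt3-1$ in the theorem of Enss and Derezi\'nski is therefore necessary. The proof combines the semiclassical scaling of slowly decaying potentials at low energy, an exactly solvable limiting model, and a positive definite kernel which makes the construction work for a whole interval of velocities.
\end{abstract}

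\section{Introduction}
\subsection{Main results}

Let
$$
H=-\sum_{i=1}^N\frac1{2m_i}\Delta_{x_i}+\sum_{i<j}V_{ij}(x_i-x_j),\qquad x_i\in\R^d,
$$
be the Hamiltonian of $N$ particles, with the center of mass removed. For $\mu>0$ let $S^{-\mu}$ be the class of $V\in C^\infty(\R^d;\R)$ such that
\begin{equation}\label{class}
|V|_{\mu,j}:=\max_{|\alpha|\le j}\sup_x\,\jx^{\mu+|\alpha|}|\partial^\alpha V(x)|<\infty,\qquad j=0,1,\dots.
\end{equation}
The system is \emph{asymptotically complete} if the eigenvectors of $H$ and the ranges of the modified channel wave operators span the whole Hilbert space. Enss \cite{En} for $N=3$ and Derezi\'nski \cite{De} for all $N$ proved that this holds whenever
$$
V_{ij}\in S^{-\mu},\qquad \mu>\mu_*:=\sqrt3-1 .
$$
Yafaev \cite{Ya} gave three-body counterexamples for $\mu<1/2$. We know of no published result that decides the question for the full class $S^{-\mu}$ at any exponent in between. In this paper we decide it at the critical exponent $\mu_*$ itself, and hence also below it.

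We use a formulation that does not depend on a choice of modifiers. Set
\begin{align*}
\cH_{\rm b}&=\Big\{\Psi\ \Big|\ \lim_{r\to\infty}\limsup_{t\to\infty}\norm{\one(|x_1-x_2|\ge r)e^{-itH}\Psi}=0\Big\},\\
\cH_{\rm s}&=\Big\{\Psi\ \Big|\ \lim_{\ep\to0}\limsup_{t\to\infty}\norm{\one(|x_1-x_2|\le \ep t)e^{-itH}\Psi}=0\Big\}.
\end{align*}
Eigenvectors of $H$ belong to $\cH_{\rm b}$. In a scattering channel each cluster is in a fixed bound state, and the relative velocities of the clusters have an absolutely continuous limiting distribution. So the range of a channel wave operator for $t\to+\infty$ lies in $\cH_{\rm b}$ if the particles $1$ and $2$ are in the same cluster, and in $\cH_{\rm s}$ otherwise.

\begin{theorem}\label{thm1}
Let $d\ge2$, $N\ge3$ and $m_1,\dots,m_N>0$. There exist $V_{ij}\in S^{-\mu_*}$ such that $\cH_{\rm b}+\cH_{\rm s}$ is not dense. In particular, $H$ is not asymptotically complete.
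\end{theorem}

The number $\mu_*$ is the positive solution of $\mu=2/(2+\mu)$. We obtain Theorem \ref{thm1} from a result on the whole critical curve.

\begin{theorem}\label{thm2}
Let $d\ge2$, $N=3$, $m_1,m_2,m_3>0$, $0<\mu<2$ and $\nu=2/(2+\mu)$. There exist $V_{12}\in S^{-\mu}$ and $V_{13}\in S^{-\nu}$ such that, with $V_{23}=0$, one has
\begin{equation}\label{main}
\lim_{m\to\infty}\norm{\one(r_m\le|x_1-x_2|\le T_m/r_m)\,e^{-iT_mH}\Psi}=1
\end{equation}
for some unit vector $\Psi$ and some sequences $r_m\to\infty$, $T_m\to\infty$.
\end{theorem}

\begin{remark}
The orthogonal complement of $\cH_{\rm b}+\cH_{\rm s}$ reduces $H$ and contains no eigenvector. In Theorem \ref{thm1} it is therefore infinite-dimensional.
\end{remark}

\begin{remark}
The potentials are built by induction. They are not radial, and $V_{12}$ changes sign infinitely often. The proof needs two-body eigenvalues of arbitrarily high multiplicity, so it does not cover $d=1$.
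\end{remark}

Let us describe the earlier work in more detail. For short-range potentials, completeness is due to Sigal--Soffer \cite{SS}; see also Graf \cite{Gr} and the monograph \cite{DG1}. The stationary theory for $\mu>\mu_*$ was developed by Skibsted \cite{Sk2,Sk3}. For $\mu\le\mu_*$, completeness of three-body systems was proved under extra hypotheses by Wang \cite{Wa}, G\'erard \cite{Ge} and Skibsted \cite{Sk1}. These hypotheses concern the negative parts of the potentials, virial inequalities, or the sign and shape of the potentials at infinity; see the discussion in \cite[Section 2.1]{Sk3}. The closest predecessor of our result is \cite{Ya}. There too, the field of a third particle creates a channel in which a pair is neither bound nor free.

The role of $\mu_*$ is seen as follows. A pair with zero internal energy has size $O(t^{2/(2+\mu)})$ at time $t$, and a receding particle exerts on it a force $O(t^{-1-\nu})$. The effect of this force between times $t$ and $2t$ is thus $O(t^{2/(2+\mu)-\nu})$. For $\nu>2/(2+\mu)$ these effects are summable over dyadic $t$, which is the basis of \cite{En,De}. On the critical curve they are merely bounded. There is then no large parameter in which to expand, and a counterexample must rest on a mechanism that loses no probability at finite coupling.

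Since $S^{-\mu_*}\subset S^{-\mu}$ for $\mu\le\mu_*$, Theorem \ref{thm1} and \cite{De} give the following.

\begin{corollary}
Let $d\ge2$, $N\ge3$, $\mu>0$, and fix the masses. Asymptotic completeness holds for all pair potentials in $S^{-\mu}$ if and only if $\mu>\sqrt3-1$.
\end{corollary}

\subsection{Notation}
We write $\jx=(1+|x|^2)^{1/2}$, $r=|x|$ and $\omega=x/r$. Unlabelled norms are Hilbert space or operator norms, and inner products are linear in the first entry. Linear maps between real spaces are extended to the complexifications without change of notation. We fix $\zeta\in C^\infty(\R;[0,1])$ with $\zeta=1$ on $(-\infty,3/2]$ and $\zeta=0$ on $[2,\infty)$. With $\mu,\nu$ as in Theorem \ref{thm2}, we put
$$
\ell=1/\mu,\qquad \kappa_0=\ell+1/2>1,\qquad \varsigma=\min\{1,(\kappa_0-1)/2\}.
$$
In Jacobi coordinates, with $x$ a multiple of $x_1-x_2$, the Hamiltonian of Theorem \ref{thm2} is
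\begin{equation}\label{H}
H=P-\Delta_y+W(y+ax),\qquad P=-\Delta_x+V(x).
\end{equation}
Here $a>0$ depends on the masses, and $V,W$ are fixed dilates of $V_{12},V_{13}$. For a vector $\xi\in\R^d$ we write $\xi=(\xi_1,\xi')$.

\subsection{Outline of the proof}
The starting point is the scaling used by Mizutani \cite{Miz} to prove Strichartz estimates for slowly decaying potentials; see also Nakamura \cite{Na}. At energy $\lambda^2\ll1$, a potential in $S^{-\mu}$ has two natural lengths, the wave length $\lambda^{-1}$ and $R=\lambda^{-2/\mu}$. On the second of these the problem is semiclassical, with parameter
$$
h=(\lambda R)^{-1}=\lambda^{2/\mu-1}.
$$
We use this scaling to design potentials. To a potential with zero-energy eigenfunctions we attach a barrier extending to $r\sim\lambda^{-1}$, followed by a well of depth $\lambda^2$ extending to $r\sim R$. The well is crossed in time $\tau=R/\lambda$. On this time scale, the limit $h\to0$ is a transport equation on an interval, coupled to a matrix that we may choose freely. Since $\tau^\nu=R$, a bump of $W$ at distance $\tau$ enters this model as a field of order one.

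The model has an explicit solution in which a state $\Xi_v$ is converted completely into a new zero-energy eigenstate. However, $\Xi_v$ depends on the velocity $v$ of the third particle, and a wave packet contains an interval of velocities. So one fixed eigenstate cannot serve as the input of the next step. We overcome this by storing information about $v$ in the state of the pair. There are two versions $\Xi_v^\pm$, for the two signs of the field. We find functions $c_j$ and signs $\ep_j$ such that one isometry, independent of $v$, maps
$$
(c_j(v))_j\longmapsto(c_j(v)\Xi_v^{\ep_j})_j .
$$
Converting the components on the right one after another restores the vector on the left, now carried by eigenfunctions located farther out. This cycle can be repeated forever. All errors are made summable by choosing the successive scales far apart, as for sparse potentials \cite{Pe}.

Three further ideas come from elsewhere. We control multiple eigenvalues by Arnold's transversality condition, following Colin de Verdi\`ere \cite{CdV}. The explicit solution is modelled on the capture of a light pulse by a cavity through time reversal of its emission, cf.\ \cite{CZKM}. The use of Gram kernels and of a reusable auxiliary state was suggested by the theory of quantum state conversion \cite{LMRSS,BY}.

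Section \ref{s2} contains the tools for zero-energy eigenfunctions, and Section \ref{s3} solves the limiting model. Section \ref{s4} realizes one step of the model by a three-body Hamiltonian. The theorems are proved in Section \ref{s5}. Appendix \ref{sA} shows how to enlarge the null space.

\section{Preliminaries}\label{s2}

\subsection{Potentials with inverse-square tails}
We call $U\in C^\infty(\Sp;\R)$ a \emph{profile} if
$$
L=-\Delta_{\Sp}+U+(d-2)^2/4
$$
has simple eigenvalues $\kappa_0^2<\kappa_1^2<\cdots$, with $\kappa_0$ as above, $\kappa_j>0$ and $\kappa_1\ge(2d+30)/\mu$. Let $Y_j$ be real normalized eigenfunctions with $Y_0>0$, and set $Y(x)=r^{-(d-1)/2}Y_0(\omega)$.

\begin{lemma}\label{profile}
For each $\delta>0$ there is a profile with $\norm{(1-\omega_1)Y_0}\le\delta$.
\end{lemma}

\begin{proof}
By the harmonic approximation \cite{Si}, the lowest eigenvalue of $-\Delta_{\Sp}+b(1-\omega_1)$ and its distance to the second are both comparable to $b^{1/2}$ as $b\to\infty$. In particular $\int(1-\omega_1)Y_0^2=O(b^{-1/2})$. Fix a large $b$. Potentials for which all eigenvalues are simple are dense in $C^\infty(\Sp)$ \cite{Al}. Make such a small perturbation, and add a constant to adjust the lowest eigenvalue.
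\end{proof}

Let $V\in C^\infty(\R^d;\R)$ equal $r^{-2}U(\omega)$ for $r\ge r_0=e^{z_0}\ge1$, where $U$ is a profile. With $z=\log r$ we have, for $r\ge r_0$,
\begin{equation}\label{cyl}
r^{\frac{d+2}2}Pr^{-\frac{d-2}2}=-\partial_z^2+L,\qquad P(u(r)Y)=\big(-u''+\ell(\ell+1)r^{-2}u\big)Y .
\end{equation}
When we work on the cylinder $\R_z\times\Sp$, we identify $\psi$ with $r^{(d-2)/2}\psi$. Its coefficient of $Y_j$ is called its $j$th component.

Let $\cQ$ be the real Hilbert space with norm $(\norm{\nabla\psi}^2+\norm{\jx^{-1}\psi}^2)^{1/2}$. On $r\ge1$ this norm is equivalent to the $H^1$ norm on the cylinder. By \eqref{cyl}, the form of $P$ on $\cQ$ is bounded, and coercive up to a compact form. Hence it has a finite-dimensional null space $\cK=\cK(V)$, and $P:\cQ\to\cQ^*$ is bounded below on the orthogonal complement of $\cK$.

For $\psi\in\cK$ and $z\ge z_0$, the $j$th component is a multiple of $e^{-\kappa_jz}$. Thus
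\begin{equation}\label{tail}
\psi=\tl(\psi)r^{-\ell}Y+\psi^\perp\quad(r\ge r_0),\qquad \norm{\psi^\perp}_{H^1(|x|\ge\rho)}=O(\rho^{1-\kappa_1}),
\end{equation}
with a linear functional $\tl$ on $\cK$. In particular $\jx^\varsigma\psi\in L^2$, and $\cK$ is the real null space of $P$ in $L^2(\R^d)$. Unless stated otherwise, $\cK$ carries the $L^2$ inner product.

We call $V$ \emph{admissible} if, for a basis $(\psi_i)$ of $\cK$, the products $\psi_i\psi_j$ with $i\le j$ are linearly independent. After increasing $r_0$ they are independent on $\{r<r_0\}$. There is then a linear map $B$, from symmetric forms on $\cK$ to $C_0^\infty(\{r<r_0\};\R)$, such that
\begin{equation}\label{control}
\int B(M)\psi\psi'\,dx=M(\psi,\psi'),\qquad\psi,\psi'\in\cK .
\end{equation}

Admissible potentials exist. Take $V=\Delta\phi/\phi$, where $\phi>0$ is smooth and equals $r^{\ell+1}Y$ for large $r$. The maximum principle, applied to $\psi/\phi$, shows that $\cK(V)=\{0\}$.

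\subsection{Perturbation of the null space}
In the next lemma, bounded symmetric forms on a real Hilbert space are identified with operators.

\begin{lemma}\label{schur}
Let $A$ be a bounded symmetric form, and let $\cL$ be an $n$-dimensional subspace with orthogonal projection $\Pi$. Assume that
\begin{itemize}
\item[\rm(i)] $\norm{Au}\ge g\norm u$ on a closed subspace of codimension at most $n$;
\item[\rm(ii)] $\norm{A\Pi}\le\eta$;
\item[\rm(iii)] $B$ is a linear map from symmetric forms on $\cL$ to bounded symmetric forms, with $B(M)|_{\cL}=M$ and $\norm B\le b$, where $b\ge1$.
\end{itemize}
Suppose $100b^2\eta\le g$, and let $M_0$ be a symmetric form on $\cL$ with $\norm{M_0}\le\eta$. Then there are $M$ and a linear map $\Gamma:\cL\to\cL^\perp$ such that
$$
\ker(A+B(M))=(1+\Gamma)\ker M_0,
$$
$$
\norm{M-M_0+A|_{\cL}}\le32b^2\eta^2/g,\qquad\norm\Gamma\le8b\eta/g .
$$
\end{lemma}

\begin{proof}
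The spectral projection $E$ of $A$ for $(-g,g)$ has rank at most $n$, and $\norm{(1-E)\Pi}\le\eta/g$. So $E$ has rank $n$ and $\norm{E-\Pi}\le\eta/g$. It follows that, for $\norm M\le3\eta$, the compression $D_M$ of $A+B(M)$ to $\cL^\perp$ is invertible with $\norm{D_M^{-1}}\le2/g$.

The block $C_M=(1-\Pi)(A+B(M))\Pi$ has norm at most $4b\eta$. Hence
$$
M\longmapsto M_0-A|_{\cL}+C_M^*D_M^{-1}C_M
$$
maps the ball $\norm M\le3\eta$ continuously into itself. At a fixed point, which exists by Brouwer's theorem, the Schur complement of $A+B(M)$ on $\cL$ equals $M_0$. Take $\Gamma=-D_M^{-1}C_M$.
\end{proof}

The following proposition allows us to change the profile and to add one null vector at a time. It is proved in Appendix \ref{sA}.

\begin{proposition}\label{enlarge}
Let $V$ be admissible. In each of the two cases below there are admissible potentials $V_T$ and isometries $\iota_T:\cK(V)\to\cK(V_T)$ such that, as $T\to\infty$,
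\begin{equation}\label{enl}
|V_T-V|_{\mu,j}\to0\quad(j\ge0),\qquad\norm{\jx^\varsigma(\iota_T\psi-\psi)}\to0\quad(\psi\in\cK(V)).
\end{equation}
\begin{itemize}
\item[\rm(1)] $V_T$ has any prescribed profile.
\item[\rm(2)] $V_T$ has the profile of $V$, and $\cK(V_T)$ is the orthogonal sum of $\iota_T\cK(V)$ and the span of a unit vector $\phi^T$. Moreover $\phi^T\to0$ in $L^2_{\rm loc}$, $\tl(\phi^T)\to+\infty$ and $\tl(\iota_T\psi)=O(1)$.
\end{itemize}
\end{proposition}

\subsection{Wave operators for the zero-energy channels}
A pair $(V,W)$ is \emph{admissible} if $V$ is admissible and $W\in C_0^\infty(\R^d;\R)$. We use the position representation of the free motion (see \cite{DG2}). Let
$$
\cD=\{\xi\in\R^d\mid1<\xi_1<2,\ |\xi'|<1\},\qquad \cU(t)\Phi(x,y)=t^{-d/2}e^{i|y|^2/4t}\Phi(x,y/t).
$$
The operator $\cU(t)$ is unitary on $L^2(\R^{2d})$, and
\begin{equation}\label{conj}
(i\partial_t-H)\,\cU(t)=\cU(t)\big(i\partial_t+t^{-2}\Delta_\xi-P-W(t\xi+ax)\big).
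\end{equation}

\begin{lemma}\label{cook}
Let $(V,W)$ be admissible. The limit $\Omega\Phi=\lim_{t\to\infty}e^{itH}\cU(t)\Phi$ exists for $\Phi\in\cK\otimes L^2(\cD)$ and defines an isometry. If $\psi\in\cK$, $g\in C_0^\infty(\cD)$, $t\ge1$ and $\supp W\subset\{|y|\le t/2\}$, then
\begin{multline}\label{cookbd}
\norm{(\Omega-e^{itH}\cU(t))\psi\otimes g}\\
\le t^{-1}\norm\psi\norm{\Delta g}+Ct^{1-\frac d2-\varsigma}\norm W_{L^2}\norm g_\infty\norm{|x|^\varsigma\one(2a|x|\ge t)\psi},
\end{multline}
where $C$ depends only on $d,\mu,a$. In Proposition \ref{enlarge}, the wave operators $\Omega_T$ of $(V_T,W)$ satisfy $\Omega_T\iota_T\to\Omega$ strongly.
\end{lemma}

\begin{proof}
If $\xi\in\cD$ and $W(t\xi+ax)\ne0$, then $2a|x|\ge t$. Integrating first in $\xi$ gives
\begin{equation}\label{oldW}
\norm{W(t\xi+ax)\psi\otimes g}\le t^{-d/2}\norm W_{L^2}\norm g_\infty\norm{\one(2a|x|\ge t)\psi}.
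\end{equation}
Since $d/2+\varsigma>1$, integration of \eqref{conj} yields the existence of $\Omega$ and \eqref{cookbd}. By \eqref{enl}, this bound is uniform in $T$ for $(V_T,W)$. The last assertion follows because $V_T\to V$ uniformly.
\end{proof}

\section{The limiting model}\label{s3}

For $f\in C^\infty([-2,2])$ put
$$
\alpha(f)=\frac{f(1)+f(-1)}{\sqrt2},\qquad\beta(f)=-i\,\frac{f(1)-f(-1)}{\sqrt2}.
$$
Let $M$ be a symmetric operator on a finite-dimensional real Hilbert space, and let $w$ be a vector in that space. The system that will arise in Section \ref{s4} is
\begin{gather}
i\partial_tf=-i\partial_sf\pm F(vt)(1-s^2)f,\label{mod1}\\
i\partial_t\psi=M\psi-\beta(f)w,\qquad\ip\psi w=\alpha(f),\label{mod2}
\end{gather}
with a parameter $v\in[1,2]$. We fix a real $F\in C_0^\infty(\R)$ with $\supp F\subset[1,13]$ and $\int F=0$, such that $F=3\pi/4$ on $[2,12]$ and $F'<0$ on $(12,13)$.

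\subsection{An explicit solution}
Define
\begin{gather*}
\varphi_v(t)=\int_{-1}^1F(v(t+1+s))(1-s^2)\,ds,\qquad p_v^\pm(t)=\prod_{k\ge0}\frac{1+e^{\pm i\varphi_v(t+2k)}}2,\\
f_v^\pm(t,s)=p_v^\pm(t+1-s)\exp\Big(\pm i\int_s^1F(v(t+s'-s))(1-s'^2)\,ds'\Big),\\
D_v^\pm(t)=p_v^\pm(t+2)-p_v^\pm(t).
\end{gather*}
Since $\varphi_v(t)=0$ for $t\ge13$, the product is locally finite, and these functions are smooth in all variables. We often omit $v$ and $\pm$.

\begin{lemma}\label{pulse}
The function $f$ solves \eqref{mod1} and satisfies $|f|\le1$. For $|s|\le2$ it equals $0$ when $t\le1$ and $1$ when $t\ge14$. Moreover $\supp D\subset[2,13]$, $\sum_{k\in\Z}D(t+2k)=1$, and
\begin{gather}
\sqrt2\,\beta(f(t))=-iD(t),\qquad\sqrt2\,\alpha(f(t))=2-3D(t)-2\sum_{k\ge1}D(t+2k),\label{ab}\\
\norm{D_v^\pm}^2=2,\qquad\operatorname{Im}\ip{\partial_vD_v^+}{D_v^+}<0 .\label{berry}
\end{gather}
\end{lemma}

\begin{proof}
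Equation \eqref{mod1} follows by differentiation. For $2\le t\le4$ we have $\varphi_v(t)=\pi$. Hence $p(t)=0$ for $t\le4$, while $p(t)=1$ for $t\ge13$. This gives the assertions preceding \eqref{ab}.

Next, $f(t,1)=p(t)$ and $f(t,-1)=e^{\pm i\varphi(t)}p(t+2)=2p(t)-p(t+2)$. Since $\sum_{k\ge1}D(t+2k)=1-p(t+2)$, we obtain \eqref{ab}. The identity $|D(t)|^2=|p(t+2)|^2-|p(t)|^2$ gives $\norm D^2=2$.

Finally,
$$
D_v^+(t)=-ie^{i\vartheta_v(t)}\sin\frac{\varphi_v(t)}2\prod_{k\ge1}\cos\frac{\varphi_v(t+2k)}2,\qquad\vartheta_v(t)=\frac12\sum_{k\ge0}\varphi_v(t+2k).
$$
Thus $\operatorname{Im}\ip{\partial_vD_v^+}{D_v^+}=\int|D_v^+|^2\partial_v\vartheta_v\,dt$. For $t\ge2$ we have $\partial_v\varphi_v(t)\le0$. For $t$ slightly below $13/v$ this inequality is strict and $D_v^+(t)\ne0$.
\end{proof}

The states to be captured are the unit vectors
$$
\Xi_v^\pm(E)=-(4\pi)^{-1/2}\int e^{iEt}D_v^\pm(t)\,dt\ \in L^2(\R).
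$$
They form a bounded subset of the Schwartz space. We now complete $f$ to an approximate solution of \eqref{mod2}.

\begin{lemma}\label{atom}
Let $\delta>0$. There exist a finite-dimensional real Hilbert space $\cA=\cB\oplus\cB'$ with $\cB\subset L^2(\R;\R)$, a symmetric operator $M$ on $\cA$, a vector $w\in\cA$ making an angle at most $\delta$ with $\cB'$, and a unit vector $e_0\in\cB'$ with $Me_0=0$ and $\ip{e_0}w=1$, such that the following holds. There are smooth functions $\psi_v^\pm(t)\in\cA\otimes\C$ of $t\ge0$ and $v\in[1,2]$ with
\begin{gather}
\norm{i\partial_t\psi-M\psi+\beta(f)w}\le\delta,\qquad\ip\psi w=\alpha(f),\label{at1}\\
\norm{\psi_v^\pm(0)-(2\Xi_v^\pm,0)}\le\delta,\qquad\psi(t)=\sqrt2\,e_0\quad(t\ge13).\label{at2}
\end{gather}
The norm in \eqref{at2} is that of $L^2(\R)\oplus\cB'$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be a large integer, and let $k$ range over the integers with $|k|\le\Lambda^2$. Let $\cB$ be spanned by the normalized indicator functions $e_k'$ of the intervals of length $1/\Lambda$ centered at $k/\Lambda$. Let $\cB'$ have an orthonormal basis $(e_k)$. Set
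$$
Me_k'=\frac k\Lambda e_k',\qquad Me_k=\pi ke_k,\qquad w=\Big(\frac2{\pi\Lambda}\Big)^{1/2}\sum_ke_k'+\sum_ke_k .
$$
The angle between $w$ and $\cB'$ tends to zero as $\Lambda\to\infty$. The function
$$
\tilde\psi(t)=\sqrt2\,e_0-\frac1{\sqrt2}\int_0^\infty D(t+u)e^{iuM}w\,du
$$
solves the differential equation in \eqref{mod2}, and it equals $\sqrt2e_0$ for $t\ge13$.

We have $\int e^{i\pi ku}D(u)\,du=2\delta_{k0}$, so the $\cB'$ component of $\tilde\psi(0)$ vanishes. Its $\cB$ component is the step function with values $2\Xi_v^\pm(k/\Lambda)$. This converges to $2\Xi_v^\pm$ in $L^2$, uniformly in $v$.

Put $K(t,E)=\int_0^\infty D(t+u)\cos(Eu)\,du$. By the symmetry $k\mapsto-k$,
$$
\sqrt2\,\ip{\tilde\psi(t)}w=2-\frac2{\pi\Lambda}\sum_kK(t,k/\Lambda)-\sum_kK(t,\pi k).
$$
Both $K$ and $\partial_tK$ are $O(\langle E\rangle^{-2})$ and Lipschitz in $E$, uniformly in $t\ge0$ and $v$. Fourier inversion and Poisson summation for $u\mapsto D(t+|u|)$ give
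$$
\frac2\pi\int K(t,E)\,dE=2D(t),\qquad\sum_{k\in\Z}K(t,\pi k)=D(t)+2\sum_{k\ge1}D(t+2k).
$$
By \eqref{ab}, the function $\epsilon(t)=\ip{\tilde\psi(t)}w-\alpha(f(t))$ and its derivative $\partial_t\epsilon$ therefore tend to zero uniformly as $\Lambda\to\infty$. Also $\epsilon(t)=0$ for $t\ge13$. Take $\psi=\tilde\psi-\epsilon e_0$.
\end{proof}

\subsection{A self-reproducing family of states}

\begin{proposition}\label{gram}
There exist an interval $I=[1,v_0]$ with $1<v_0\le2$, signs $\ep_j\in\{+,-\}$, and continuous functions $c_j:I\to\C$, $j\in\N$, with the following properties. The series $\sum_j|c_j|^2$ converges uniformly and is not identically zero. There is an isometry of real Hilbert spaces
$$
O:l^2(\N;\R)\to l^2(\N;L^2(\R;\R))\oplus l^2(\N;\R)
$$
such that
\begin{equation}\label{cycle}
O\,(c_j(v))_j=\big((c_j(v)\Xi_v^{\ep_j})_j,\,0\big),\qquad v\in I .
\end{equation}
\end{proposition}

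\begin{proof}
Let $\Gamma(v,v')=\ip{\Xi_v^+}{\Xi_{v'}^+}=\frac12\ip{D_v^+}{D_{v'}^+}$. Since $D_v^-=\overline{D_v^+}$, the Gram kernel of $\Xi^-$ is $\overline\Gamma$. By \eqref{berry}, the kernel
$$
Q(v,v')=i\,\frac{\Gamma(v,v')-1}{v-v'}
$$
is smooth and Hermitian, and $Q(v,v)>0$. Set
$$
G(v,v')=(\min\{v,v'\}-1)\,Q(v,v').
$$
In the sense of distributions,
$$
\partial_v\partial_{v'}G=Q(v,v)\delta(v-v')+G_1(v,v')
$$
with a bounded Hermitian kernel $G_1$. If $I$ is short enough, the right side defines a positive operator on $L^2(I)$. As $G$ vanishes for $v=1$ and for $v'=1$, it is the integral of the right side over $[1,v]\times[1,v']$. Hence $G$ is positive semidefinite on $I\times I$. Mercer's theorem gives a uniformly convergent expansion $G(v,v')=\sum_kb_k(v)\overline{b_k(v')}$ with continuous $b_k$.

The product $\overline Q\,(\Gamma-1)=-i(v-v')|Q|^2$ is purely imaginary. Therefore
\begin{equation}\label{key}
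\overline G\,\Gamma+G\,\overline\Gamma=\overline G+G .
\end{equation}
Let $(c_j)$ list the functions $\overline{b_k}$ and $i\overline{b_k}$, with sign $+$, and the functions $b_k$ and $ib_k$, with sign $-$.

By \eqref{key}, the curves $(c_j(v))_j$ and $(c_j(v)\Xi_v^{\ep_j})_j$ have the same sesquilinear Gram kernel. Their bilinear Gram kernels both vanish, since $1+i^2=0$. So their real and imaginary parts have the same real inner products. This defines a real isometry between the closed real spans of these parts, which maps the first curve to the second. Extend it by mapping the orthogonal complement identically into the summand $l^2(\N;\R)$.
\end{proof}

\section{Realization of one step}\label{s4}

We call $(V',W')$ a \emph{$k$-modification} of $(V,W)$ if both pairs are admissible,
$$
\norm{V'-V}_\infty+\norm{W'-W}_\infty\le2^{-k},
$$
and, for $j\le k$,
$$
|V'|_{\mu,j}\le\max\{|V|_{\mu,j},C_j\}+2^{-k},\qquad|W'|_{\nu,j}\le\max\{|W|_{\nu,j},C_j\}+2^{-k}.
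$$
The constants $C_j$ are fixed in \eqref{Cj} below and depend only on $j,d,\mu,a$. A finite succession of modifications with distinct indices greater than $k$ is a $k$-modification.

The aim of this section is the following result. From now on $v$ stands for $\xi_1$.

\begin{theorem}\label{step}
For each $\delta>0$ there is a finite-dimensional subspace $\cB\subset L^2(\R;\R)$, with orthogonal projection $\pi_\cB$, such that $\sup_v\norm{(1-\pi_\cB)\Xi_v^\pm}\le\delta$ and the following holds.

Let $(V,W)$ be admissible, and let $S:\cB\oplus\R^p\to\cK(V)$ be an isometry. Let $g\in L^2(\cD)$ and $G\in L^2(\cD;\C^p)$ have norms at most $1$. Fix a sign and $k\in\N$. Then there exist a $k$-modification $(V',W')$ with wave operator $\Omega'$, an isometry $S':\R\oplus\R^p\to\cK(V')$, and a real function $\Theta$ on $\cD$ such that
\begin{gather}
\norm{\Omega'\big[e^{i\Theta}S'(g,G)\big]-\Omega\big[S(g\,\pi_\cB\Xi_v^\pm,G)\big]}\le\delta,\label{step1}\\
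\norm{S'(0,\cdot)-S(0,\cdot)}\le\delta,\qquad\norm{\one(|x|\le k)S'(1,0)}\le\delta.\label{step2}
\end{gather}
\end{theorem}

In the next three subsections we fix an admissible $V$, a symmetric operator $M$ on $\cK=\cK(V)$, a vector $w\in\cK$ and a number $\gamma>0$ such that
\begin{equation}\label{port}
\tl(\psi)=\gamma\ip\psi w,\qquad\psi\in\cK .
\end{equation}
Constants may depend on these data. For $\lambda\to0$ we put
$$
R=\lambda^{-2/\mu},\qquad h=(\lambda R)^{-1},\qquad\tau=R/\lambda .
$$
Thus $R^{-1/2}=\lambda^\ell$, $\tau^{-1}=\lambda^2h=\lambda^{2\ell+1}$ and $\tau^\nu=R$.

\subsection{The semiclassical well}
We first construct the potential on the scale $\varrho=\lambda r$, using Milne's amplitude--phase representation \cite{Mil}. For $0<\varrho\le3$ let
$$
g_1=\gamma\varrho^{-\ell},\qquad g_2=\frac{\varrho^{\ell+1}}{(2\ell+1)\gamma}.
$$
Their Wronskian is $1$, so $g_1+ig_2=Ae^{i\theta}$ with $A>0$ and $\theta'=A^{-2}$. Extend $A$ to a smooth positive function equal to $1$ for $\varrho\ge4$, and extend $\theta,g_1,g_2$ by the same relations. Then $g_j''=V_0g_j$, where $V_0=A''/A-A^{-4}$. We have $V_0=\ell(\ell+1)\varrho^{-2}$ for $\varrho\le3$. For $\varrho\ge4$ we have, with some $\varrho_0$,
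$$
V_0=-1,\qquad g_1=\cos(\varrho+\varrho_0),\qquad g_2=\sin(\varrho+\varrho_0).
$$

With a parameter $\sigma\in[0,h^2]$ to be chosen, define
\begin{align*}
b_\lambda(r)&=\lambda^2(1-\zeta(\lambda r))\,\zeta(r/3R),\\
q_\lambda(r)&=\lambda^2\zeta\Big(\frac r{2R}\Big)\Big[V_0(\lambda r)-\frac{\ell(\ell+1)}{(\lambda r)^2}+\Big(1-\zeta\Big(\frac{\lambda r}2\Big)\Big)\frac rR\Big]+\sigma b_\lambda(r).
\end{align*}
Then $\supp q_\lambda\subset[3/(2\lambda),6R]$ and $|q_\lambda|\le Cb_\lambda$. Moreover
\begin{equation}\label{linear}
\ell(\ell+1)r^{-2}+q_\lambda(r)=\lambda^2(r/R-1+\sigma),\qquad4/\lambda\le r\le3R,
\end{equation}
and the left side is positive for $r\ge3R$.

The bump to be added to $W$ is
$$
W_\lambda(y)=\pm R^{-1}W_0(y/\tau),\qquad W_0(y)=a^{-1}\zeta(|y'|/13)\int_0^{y_1}F(u)\,du .
$$
It is supported in $\{y_1\ge\tau,\ |y|\le30\tau\}$. For $\xi\in\cD$, $t>0$ and $|x|\le2R$, Taylor's formula gives
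\begin{equation}\label{dipole}
W_\lambda(t\xi+ax)=W_\lambda(t\xi)\pm\tau^{-1}F(vt/\tau)\,\omega_1r/R+O(\lambda/\tau).
\end{equation}

The part of $q_\lambda$ that depends on $\gamma$ lies in $r\le4/\lambda$, where it contributes $O(\lambda^{2-\mu})$ to the seminorms \eqref{class}. Since $\lambda^2R^\mu=1$ and $\tau^\nu=R$, there are constants $C_j$ depending only on $j,d,\mu,a$ such that
\begin{equation}\label{Cj}
\limsup_{\lambda\to0}|q_\lambda|_{\mu,j}\le C_j,\qquad\limsup_{\lambda\to0}|W_\lambda|_{\nu,j}\le C_j .
\end{equation}

On the scale $X=r/R$ we use the Airy transform
$$
\cI f(X)=(2\pi h)^{-1/2}\int e^{-i(s^3/3+s(X-1))/h}\zeta(|s|)f(s)\,ds .
$$
By Plancherel's theorem, $\norm{\cI f}_{L^2(\R)}\le2\sup|f|$. From now on $\lambda\to0$ along the sequence defined by
$$
2/(3h)-\pi/4+\varrho_0\in2\pi\Z .
$$
Uniformly for $f$ in bounded subsets of $C^\infty([-2,2])$, we have
\begin{align}
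(-h^2\partial_X^2+X-1)\cI f&=h\,\cI(-if')+O(h^\infty)&&\text{in }L^2(0,4),\label{I1}\\
X\,\cI f&=\cI((1-s^2)f)+O(h)&&\text{in }L^2(0,4),\label{I2}\\
\cI f&=O(h^\infty)&&\text{in }C^2([3/2,4]),\label{I3}
\end{align}
and, in $C^2([0,9])$ as a function of $\varrho$,
\begin{equation}\label{I4}
\cI f(h\varrho)=\alpha(f)\cos(\varrho+\varrho_0)+\beta(f)\sin(\varrho+\varrho_0)+O(h).
\end{equation}
Indeed, the derivative $s^2+X-1$ of the phase does not vanish if $X\ge3/2$, or if $X\ge0$ and $|s|\ge3/2$. So \eqref{I1}--\eqref{I3} follow by integration by parts. Formula \eqref{I4} is the stationary phase expansion at $s=\pm1$.

In the same way, on $[0,4]$ and with all derivatives,
\begin{equation}\label{I5}
\cI1=(2\pi)^{1/2}h^{-1/6}\Ai(h^{-2/3}(X-1))+O(h^\infty).
\end{equation}
Since $\int_{-T}^\infty\Ai^2\sim\pi^{-1}T^{1/2}$, we get $\norm{\zeta\,\cI1}_{L^2(0,\infty)}^2\to2$.

The model is embedded in $L^2(\R^d)$ by
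$$
J_\lambda^0(\psi,f)=\psi+R^{-1/2}(\zeta\,\cI f)(r/R)\,Y .
$$
By \eqref{I4}, the second term tends to zero in $L^2_{\rm loc}$. In particular it is asymptotically orthogonal to $\cK$.

\subsection{The new null space}

\begin{proposition}\label{null}
One can choose $\sigma=\sigma_\lambda\in[0,h^2]$ and $M_\lambda\to M$ so that, for small $\lambda$,
$$
V_\lambda=V+\tau^{-1}B(M_\lambda)+q_\lambda
$$
is admissible and there is a linear bijection $\psi\mapsto\psi^\lambda$ from $\ker M$ onto $\cK(V_\lambda)$ with
\begin{equation}\label{null1}
\norm{\psi^\lambda-J_\lambda^0(\psi,\ip\psi w/\sqrt2)}\to0,\qquad\norm{|x|^\varsigma\one(r\ge6R)\psi^\lambda}=O(\tau^{-2}).
\end{equation}
\end{proposition}

\begin{proof}
The equation $(P+q_\lambda)u=0$ separates in $r\ge r_0$. We find its decaying solutions there and then match them to the interior.

\emph{The component $j=0$.} Let $u_\lambda(r)Y$ be the solution for which $u_\lambda$ is a positive multiple of $r^{-\ell}$ on $r\ge6R$. The potential is positive on $r\ge3R$, so $u_\lambda$ is positive and decreasing there.

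By \eqref{linear}, on $[4/\lambda,3R]$ we have $u_\lambda=c\Ai+c'\Bi$, with argument $h^{-2/3}(r/R-1+\sigma)$. The inequalities $u_\lambda>0>u_\lambda'$ at $r=3R$ give $c>0$ and
$$
-c\Ai/\Bi<c'<c|\Ai'|/\Bi'
$$
at that point. Hence $c'\Bi=O(ch^\infty)$ on the whole interval, and likewise for its derivative. By \eqref{I5} we may normalize $u_\lambda$ so that, on this interval,
$$
u_\lambda=(\sqrt2\gamma)^{-1}R^{-1/2}\,\cI1(r/R+\sigma)+O(h^\infty).
$$

For $3/2\le\varrho\le4$, the equation for $u_\lambda$ in the variable $\varrho$ differs from that for $g_1$ by a potential of size $O(h)$. So \eqref{I4} shows that $u_\lambda=\gamma^{-1}R^{-1/2}(g_1+O(h))$ in $C^1$ there. Consequently
$$
u_\lambda=(1+O(h))r^{-\ell}+O(h/\tau)\,r^{\ell+1},\qquad r_0\le r\le3/(2\lambda),
$$
where the two coefficients are independent of $r$. These formulas imply
\begin{equation}\label{u0}
\norm{u_\lambda-r^{-\ell}-(\sqrt2\gamma)^{-1}R^{-1/2}(\zeta\,\cI1)(r/R)}_{L^2(r_0,\infty)}\to0 .
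\end{equation}
Here we used that $h\partial_X\cI1$ is bounded in $L^2$ and $\sigma\le h^2$. We also have $u_\lambda=O(h^\infty)r^{-\ell}$ for $r\ge6R$.

\emph{The components $j\ge1$.} Let $A_\sigma=-\partial_z^2+L+r^2q_\lambda$ on $(z_0,\infty)\times\Sp$, with the Dirichlet condition. Its essential spectrum starts at $\kappa_0^2>1$. The potential $r^2q_\lambda$ is $O(h^{-2})$ and is supported in a $z$-interval of length $O(\log(1/h))$. By Neumann bracketing, $A_0$ has $O(h^{-d-1})$ eigenvalues below $1$.

If $u$ is a normalized eigenfunction of $A_\sigma$ with eigenvalue below $1$, then
$$
\kappa_0^2-1\le|\ip{r^2q_\lambda u}u|\le C\ip{r^2b_\lambda u}u .
$$
So these eigenvalues increase with $\sigma$ at a rate bounded below. Each of them therefore lies in $[-\eta,\eta]$, where $\eta<1$, only on a set of $\sigma$ of measure $O(\eta)$. We can thus choose $\sigma\in[0,h^2]$ with $\norm{A_\sigma^{-1}}\le Ch^{-d-3}$.

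The $j$th decaying solution with value $1$ at $z_0$ is
$$
u_j=e^{-\kappa_j(z-z_0)}-A_\sigma^{-1}\big(r^2q_\lambda e^{-\kappa_j(z-z_0)}\big),
$$
where $A_\sigma$ acts on the $j$th component. On $\supp q_\lambda$ the exponential is at most $(\lambda r_0)^{\kappa_1}$. In the graph norm of $-\partial_z^2+\kappa_j^2$, and uniformly in $j\ge1$, it follows that
\begin{equation}\label{uj}
u_j-e^{-\kappa_j(z-z_0)}=O(h^{-d-7}\lambda^{\kappa_1})=O(\tau^{-4}).
\end{equation}
The last step uses $\kappa_1\ge(2d+30)/\mu$.

\emph{Matching.} Let $u_0(z)$ be the multiple of $r^{-1/2}u_\lambda$ with $u_0(z_0)=1$. Put $\beta_j=-u_j'(z_0)-\kappa_j$ for $j\ge0$. We have shown that $\sup_j|\beta_j|=o(1/\tau)$. By the trace theorem, the form
$$
\mathfrak b(\phi,\tilde\phi)=\sum_j\beta_j\phi_j(z_0)\tilde\phi_j(z_0),
$$
where $\phi_j$ denotes the $j$th component, has norm $o(1/\tau)$ on $\cQ$.

Let $M'$ be any symmetric form on $\cK$. The null spaces of $P+\mathfrak b+B(M')$ and $P+q_\lambda+B(M')$ are in bijection: one keeps the function on $r\le r_0$, and replaces $e^{-\kappa_j(z-z_0)}$ by $u_j$ outside.

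Apply Lemma \ref{schur} in $\cQ$ with $A=P+\mathfrak b$, $\cL=\cK$, $M_0=M/\tau$ and $\eta=C/\tau$. It gives $M'=M_\lambda/\tau$ with $M_\lambda\to M$, for which the first null space is $(1+O(1/\tau))\ker M$. Define $\psi^\lambda$ through the bijection.

Then $\psi^\lambda\to\psi$ in $H^1(r<r_0)$. Products of a basis of $\ker M$ are independent on this ball, so $V_\lambda$ is admissible. Finally, \eqref{null1} follows from \eqref{tail}, \eqref{port}, \eqref{u0} and \eqref{uj}. Here we use that the passage from the cylinder norm to $\norm{|x|^\varsigma\,\cdot\,}$ costs a factor $CR^{1+\varsigma}\le C\tau^2$ on $r\le6R$, and that $u_j$ is a multiple of $e^{-\kappa_jz}$ beyond.
\end{proof}

\subsection{The semiclassical limit}
Let $P_\lambda=-\Delta+V_\lambda$. We call $(\psi,f)\in(\cK\otimes\C)\times C^\infty([-2,2])$ \emph{compatible} if $\ip\psi w=\alpha(f)$.

\begin{lemma}\label{quasi}
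Let $\epsilon>0$. There are linear maps $J_\lambda$ from compatible pairs to $C_0^\infty(\R^d)$, with supports in $\{r\le2R\}$, such that
\begin{gather}
\norm{J_\lambda(\psi,f)-J_\lambda^0(\psi,f)}=o(1),\label{J1}\\
\norm{\tau P_\lambda J_\lambda(\psi,f)-J_\lambda^0(M\psi-\beta(f)w,-if')}\le\epsilon(\norm\psi+|\beta(f)|)+o(1),\label{J2}\\
\norm{(\omega_1r/R)J_\lambda(\psi,f)-J_\lambda^0(0,(1-s^2)f)}\le4\norm{(1-\omega_1)Y_0}\sup|f|+o(1),\label{J3}
\end{gather}
uniformly on bounded sets. Moreover $J_\lambda(\psi,0)=\zeta(r/R)(\psi+\tau^{-1}\chi)$, where $\chi\in C_0^\infty$ depends linearly on $\psi$ and is independent of $\lambda$.
\end{lemma}

\begin{proof}
Write $\alpha=\alpha(f)$ and $\beta=\beta(f)$, and let
$$
Z=(1-\zeta(r/r_0))\frac{r^{\ell+1}}{(2\ell+1)\gamma}\,Y .
$$
Then $PZ\in C_0^\infty$. Green's formula, \eqref{tail} and \eqref{port} give $\ip{PZ}{\psi'}=-\ip w{\psi'}$ for $\psi'\in\cK$. By \eqref{control}, the function
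$$
B(M)\psi+\beta PZ-(M\psi-\beta w)
$$
is therefore orthogonal to $\cK$. Since $C_0^\infty$ is a core for $P$, this function lies in the $L^2$ closure of $PC_0^\infty$. So we can choose $\chi\in C_0^\infty$, linear in $(\psi,\beta)$, with
\begin{equation}\label{chi}
\norm{P\chi+B(M)\psi+\beta PZ-(M\psi-\beta w)}\le\epsilon(\norm\psi+|\beta|).
\end{equation}
Set
\begin{gather*}
u(r)=R^{-1/2}\Big[\zeta(\lambda r/4)(\alpha g_1+\beta g_2)(\lambda r)+(1-\zeta(\lambda r/4))\,\cI f(r/R)\Big],\\
J_\lambda(\psi,f)=\zeta(r/R)\Big[\psi+\tau^{-1}\chi+(1-\zeta(r/r_0))\big(u-\tl(\psi)r^{-\ell}\big)Y\Big].
\end{gather*}
Compatibility means that $\tl(\psi)=\gamma\alpha$. We examine three regions.

For $\lambda r\le3/2$ we have $J_\lambda=\psi+\tau^{-1}(\chi+\beta Z)$ and $q_\lambda=0$. Hence
$$
\tau P_\lambda J_\lambda=P\chi+B(M)\psi+\beta PZ+o(1)
$$
there, and \eqref{chi} applies.

For $\lambda r\ge3/2$ we have $J_\lambda=\zeta(r/R)(uY+\psi^\perp)$. By \eqref{tail}, the term $\psi^\perp$ contributes $O(\tau\lambda^{\kappa_1-1})=o(1)$ to $\tau P_\lambda J_\lambda$. On $3/2\le\lambda r\le8$, the equation for $g_1,g_2$ and \eqref{I4} show that the coefficient of $Y$ in $P_\lambda(uY)$ is $O(\lambda^2hR^{-1/2})$. So $\tau P_\lambda(uY)$ has norm $O(h^{1/2})$ there.

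For $\lambda r\ge8$, formulas \eqref{linear}, \eqref{I1} and \eqref{I3} give, in $L^2$,
$$
\tau P_\lambda(\zeta(r/R)uY)=J_\lambda^0(0,-if')+O(h).
$$

By \eqref{I4}, the second term of $J_\lambda^0$ has norm $O(h^{1/2})$ on $\lambda r\le8$. Elements of $\cK$ have norm $o(1)$ on $\lambda r\ge3/2$. This proves \eqref{J2}.

It also proves \eqref{J1}, since $u-\tl(\psi)r^{-\ell}=O(R^{-1/2})$ on $\lambda r\le8$. Finally, \eqref{J3} follows from \eqref{J1}, \eqref{I2} and $\norm{(r/R)\one(r\le2R)\psi}\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{step}}
It suffices to prove the assertions with $C\delta$ in place of $\delta$, where $C$ depends only on $F$. Take $\cA=\cB\oplus\cB'$, $M$, $w$, $e_0$ and $\psi_v^\pm$ from Lemma \ref{atom}. By \eqref{at2}, $\norm{(1-\pi_\cB)\Xi_v^\pm}\le\delta$. Since the wave operators are isometries, we may assume that $g$ and $G$ are smooth with compact support in $\cD$.

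\emph{Preparation.} Apply Lemma \ref{profile} and Proposition \ref{enlarge}(1) to arrange $\norm{(1-\omega_1)Y_0}\le\delta$. Then apply Proposition \ref{enlarge}(2) $\dim\cB'$ times. By Lemma \ref{cook}, these operations change $V$, $S$ and the second vector in \eqref{step1} as little as we wish. We keep the notation $V,S,\Omega$.

We can ensure that $\norm{\one(|x|\le k)\phi}\le\delta\norm\phi$ on the span of the added vectors. We can also ensure that the vector in $\cK$ representing $\tl$ makes an angle at most $\delta$ with the last added vector.

Extend $S$ to an isometry on $\cA\oplus\R^p$ that maps $\cB'$ onto the span of the added vectors. Choose it so that the $\cB'$ component of $w$ goes to a positive multiple of the last one. Then $Sw$ makes an angle at most $2\delta$ with $\tl$. Compose $S$ with a rotation of $\cK$ through this angle, so that $Sw$ becomes a positive multiple of $\tl$. This changes the quantities in \eqref{step1} and \eqref{step2} by at most $C\delta$.

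We now identify $\cA\oplus\R^p$ with its image in $\cK$, and extend $M$ by zero to the orthogonal complement of $\cA$. Then \eqref{port} holds for some $\gamma>0$. Let $V_\lambda$ be given by Proposition \ref{null}. Let $H_\lambda$ and $\Omega_\lambda$ correspond to the pair $(V_\lambda,W+W_\lambda)$.

For small $\lambda$ this pair is a modification of $(V,W)$ with any prescribed index. This follows from \eqref{Cj}, because $q_\lambda$ and $W_\lambda$ tend to zero uniformly, their supports recede to infinity, and $V$ is homogeneous of degree $-2$ there.

\emph{An approximate solution.} Put $\Theta(t,\xi)=-\int_0^tW_\lambda(t'\xi)\,dt'$. This function vanishes for $t\le\tau/2$ and is independent of $t$ for $t\ge13\tau$. Its derivatives in $\xi$ are $O(\lambda^{-1})$. Define
$$
\Phi_\lambda(t)=e^{i\Theta(t,\xi)}J_\lambda\Big(\tfrac12g(\xi)\psi_v^\pm(t/\tau)+G(\xi),\ \tfrac12g(\xi)f_v^\pm(t/\tau)\Big).
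$$
The pair in parentheses is compatible, and so are its derivatives in $t$ and $\xi$. This follows from \eqref{at1} and $\ip Gw=0$. Note also that $MG=0$.

Choose $\epsilon$ in Lemma \ref{quasi} small enough. Then \eqref{mod1}, \eqref{at1}, \eqref{dipole} and \eqref{J1}--\eqref{J3} give
\begin{equation}\label{res}
\norm{(i\partial_t-P_\lambda-W_\lambda(t\xi+ax))\Phi_\lambda(t)}\le(C\delta+o(1))\tau^{-1},\qquad0<t\le60\tau .
\end{equation}

Two more terms occur in \eqref{conj}. Fix a large $T$, and let $C'$ denote constants independent of $T$ and $\lambda$. First,
$$
\int_T^{60\tau}t^{-2}\norm{\Delta_\xi\Phi_\lambda}\,dt\le C'(T^{-1}+\lambda^{-2}\tau^{-1})=C'(T^{-1}+h).
$$
Second, $W(t\xi+ax)\Phi_\lambda(t)$ vanishes for $t\ge\tau$, since $|x|\le2R\ll\tau$ on the support of $\Phi_\lambda$. For $T\le t\le\tau$ we have $f_v^\pm(t/\tau)=0$. By the last statement of Lemma \ref{quasi} and \eqref{oldW}, the norm of this term is then at most $C't^{-1-\varsigma}$.

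Integrating \eqref{conj}, we obtain
\begin{equation}\label{duh}
\norm{e^{60i\tau H_\lambda}\cU(60\tau)\Phi_\lambda(60\tau)-e^{iTH_\lambda}\cU(T)\Phi_\lambda(T)}\le C\delta+C'T^{-\varsigma}+o(1).
\end{equation}

\emph{The two ends.} As $\lambda\to0$, the second vector in \eqref{duh} tends to $e^{iTH}\cU(T)\Phi$, where $\Phi=\frac12g\psi_v^\pm(0)+G$. As $T\to\infty$, this tends to $\Omega\Phi$. By \eqref{at2}, $\Phi$ is within $\delta$ of $S(g\pi_\cB\Xi_v^\pm,G)$.

At the other end, $\Phi_\lambda(60\tau)=e^{i\Theta}J_\lambda(ge_0/\sqrt2+G,\,g/2)$, where now $\Theta=\Theta(60\tau,\cdot)$. By \eqref{J1} and \eqref{null1}, this equals
$$
e^{i\Theta}\big(ge_0^\lambda/\sqrt2+G^\lambda\big)+o(1).
$$
Apply \eqref{cookbd} to the main term, for the pair $(V_\lambda,W+W_\lambda)$ and $t=60\tau$. The first term of that bound is $O(h)$. The second is $O(\tau^{-1})$, by \eqref{null1} and $\norm{W+W_\lambda}_{L^2}=O(\tau^{d/2})$. Hence the first vector in \eqref{duh} is
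$$
\Omega_\lambda\big[e^{i\Theta}(ge_0^\lambda/\sqrt2+G^\lambda)\big]+o(1).
$$

By \eqref{null1}, $\psi^\lambda\to\psi$ for $\psi\in\R^p$, and
$$
e_0^\lambda/\sqrt2=e_0/\sqrt2+\tfrac12J_\lambda^0(0,1)+o(1).
$$
The function $J_\lambda^0(0,1)$ tends to zero locally, and its squared norm tends to $2$. So the map $(c,\psi)\mapsto ce_0^\lambda/\sqrt2+\psi^\lambda$ is within $o(1)$ of an isometry $S':\R\oplus\R^p\to\cK(V_\lambda)$, and $S'$ satisfies \eqref{step2}. Taking first $T$ large and then $\lambda$ small in \eqref{duh} gives \eqref{step1}. \qed

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{s5}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $I$, $c_j$, $\ep_j$ and $O$ from Proposition \ref{gram}. Choose $g_1\in L^2(\cD)$ supported in $\{\xi_1\in I\}$ with $\sum_j\norm{c_jg_1}^2=1$. Put $\delta_m=2^{-m}$, and choose integers $n_m\ge1$ with $\sum_{j>n_m}\norm{c_jg_1}^2\le\delta_m^2$.

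We shall construct admissible pairs $(V_m,W_m)$, orthonormal vectors $\psi_{m,j}\in\cK(V_m)$ for $j\le n_m$, and functions $g_m$ with $|g_m|=|g_1|$. Let $H_m$ and $\Omega_m$ be the Hamiltonian and the wave operator of $(V_m,W_m)$, and let
$$
\Phi_m=\sum_{j\le n_m}\psi_{m,j}\otimes c_jg_m .
$$
We require
\begin{equation}\label{ind}
\norm{\Omega_{m+1}\Phi_{m+1}-\Omega_m\Phi_m}\le5\delta_m,\qquad\norm{\one(|x|\le m)\Phi_{m+1}}\le\delta_m .
\end{equation}
For $m=1$, take $W_1=0$ and use Proposition \ref{enlarge}(2) to obtain $\dim\cK(V_1)=n_1$.

Suppose that the $m$th objects are given. Choose $T_m\ge m$ with
\begin{equation}\label{Tm}
\norm{e^{-iT_mH_m}\Omega_m\Phi_m-\cU(T_m)\Phi_m}+\norm{\one(|x|\ge T_m/m)\Phi_m}\le\delta_m .
\end{equation}
Then choose $k_m\ge m$, larger than $k_{m-1}$ if $m>1$, with $2^{-k_m}T_m\le\delta_m$. All modifications in this round will have distinct indices greater than $k_m$. Thus $(V_{m+1},W_{m+1})$ will be a $k_m$-modification of $(V_m,W_m)$.

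Put $n=n_{m+1}$ and $\delta=\delta_m/n^2$, and take $\cB$ from Theorem \ref{step}. In the target space of $O$, consider the finite-dimensional subspaces $O\R^{n_m}$ and $\cB^n$. There is an isometry $O\R^{n_m}\to\cK(V_m)$ that sends the image of the $j$th unit vector to $\psi_{m,j}$. By repeated use of Proposition \ref{enlarge}(2), we extend it to an isometry $S$ from $O\R^{n_m}+\cB^n$ into the null space. By Lemma \ref{cook}, we can do so while changing $\Omega_m\Phi_m$ by at most $\delta_m$.

By \eqref{cycle},
$$
\norm{O(c_jg_m)_{j\le n_m}-(c_jg_m\pi_\cB\Xi_v^{\ep_j})_{j\le n}}\le\delta_m+\delta_{m+1}+\delta .
$$
At this cost we replace the state by $S(c_jg_m\pi_\cB\Xi_v^{\ep_j})_{j\le n}$.

Now apply Theorem \ref{step} $n$ times. The $j$th application uses the $j$th copy of $\cB$ and the sign $\ep_j$. The space $\R^p$ consists of the copies of $\cB$ not yet used and the $j-1$ vectors already produced. Each application multiplies all components by one common phase.

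At the end we have orthonormal vectors $\psi_{m+1,j}$ and a state of the required form $\Phi_{m+1}$. The total error is at most $2\delta_m+\delta_{m+1}+(n+1)\delta\le5\delta_m$. By \eqref{step2}, $\norm{\one(|x|\le m)\psi_{m+1,j}}\le n\delta$ for each $j$. This proves \eqref{ind} and completes the induction.

By the definition of a modification, $(V_m,W_m)$ converges uniformly to a pair $(V,W)$. For each $j$, the seminorms $|V_m|_{\mu,j}$ and $|W_m|_{\nu,j}$ are bounded in $m$. The Arzel\`a--Ascoli theorem shows that $V\in S^{-\mu}$ and $W\in S^{-\nu}$. Let $H$ be given by \eqref{H}. Then
$$
T_m\norm{H-H_m}\le2^{1-k_m}T_m\le2\delta_m .
$$
By \eqref{ind}, the limit $\Psi=\lim\Omega_m\Phi_m$ exists. It is a unit vector, since $\norm{\Phi_m}\to1$. Together with \eqref{Tm}, these facts give
$$
\norm{e^{-iT_mH}\Psi-\cU(T_m)\Phi_m}\to0 .
$$
The operator $\cU(t)$ commutes with functions of $x$. So \eqref{ind} and \eqref{Tm} imply
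$$
\norm{\one(m-1\le|x|\le T_m/m)e^{-iT_mH}\Psi}\to1 .
$$
This yields \eqref{main}, with $r_m$ a small multiple of $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $\mu=\mu_*$ in Theorem \ref{thm2}, so that $\nu=\mu_*$. If $N>3$, let the other particles be free, and tensor $\Psi$ with a unit vector in the remaining Jacobi coordinates. Then \eqref{main} still holds.

For $\Psi'\in\cH_{\rm b}\cup\cH_{\rm s}$, the norm in \eqref{main} with $\Psi'$ in place of $\Psi$ tends to zero. Hence $\ip\Psi{\Psi'}=\ip{e^{-iT_mH}\Psi}{e^{-iT_mH}\Psi'}$ vanishes.
\end{proof}

\appendix
\section{Proof of Proposition \ref{enlarge}}\label{sA}

Let $U$ be the profile of $V$ and $n=\dim\cK$. In this appendix, norms without a subscript are those of $\cQ$ and $\cQ^*$, and $\ip\cdot\cdot$ is the $L^2$ product on the cylinder. We use unique continuation in the following form: a solution of $(-\Delta+q)u=0$ with smooth $q$ on a connected manifold is zero if it vanishes on an open set.

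\emph{Step 1: an operator on the whole cylinder.} We construct $\cP=-\partial_z^2+L+q$, where $q$ is smooth and vanishes for $z\le0$. We also construct $\eta\in C_0^\infty(\{z>0\})$ such that
$$
\cP'=\cP+\ip\cdot\eta\,\eta:H^1\to H^{-1}
$$
is invertible.

In case (1), let $U'$ be the new profile. Take $q=(1-\zeta(z))(U'-U)$ and $\eta=0$. Then $L+q$ is a convex combination of two operators bounded below by $\kappa_0^2$, so $\cP\ge\kappa_0^2$.

In case (2), choose $J$ such that an element of $\cK$ is determined by its components of index $j\le J$ on $z\ge z_0$. This is possible by unique continuation. Choose $j_*$ with $\kappa_*:=\kappa_{j_*}>5\kappa_J$. By rescaling a shallow well, choose $q_0\in C_0^\infty((0,\infty))$ such that $-\kappa_*^2$ is the only negative eigenvalue of $-\partial_z^2+q_0$. The null space of $\cP_0=-\partial_z^2+L+q_0$ is then spanned by one function $\phi_0=u(z)Y_{j_*}$.

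For $j<j_*$, let $Z_j\ne0$ solve $\cP_0Z_j=0$, have only a $j$th component, and decay as $z\to+\infty$. Let $Z_-\ne0$ be a solution that has only a zeroth component and decays as $z\to-\infty$. These functions and $\phi_0$ are linearly independent on every open set. So there is $f\in C_0^\infty(\{z>0,\ \phi_0\ne0\})$ that is orthogonal to $\phi_0$ and to all $Z_j$, but not to $Z_-$.

Solve $\cP_0\phi_1=f$ in $H^1$. For small $\epsilon>0$ set
$$
\phi=\phi_0+\epsilon\phi_1,\qquad q=q_0-\epsilon f/\phi .
$$
Then $\cP\phi=0$. Since $\epsilon$ is small, $\ker\cP=\R\phi$.

By the one-dimensional Green formula, the components of $\phi$ of index $j<j_*$ vanish for $z\le0$. For the same reason, its zeroth component is a nonzero multiple of $e^{-\kappa_0z}$ for large $z$. Choose $\eta$ with $\ip\phi\eta=1$. If $\cP'u=0$, pairing with $\phi$ gives $\ip u\eta=0$, and then $u=0$. So $\cP'$ is invertible.

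\emph{Step 2: keeping the old null space.} Let $P_T=P+r^{-2}q(\log r-T,\omega)$. The added potential is $O(e^{(\mu-2)T})$ in every seminorm $|\cdot|_{\mu,j}$. Let $\eta_T=\eta(\cdot-T)$ and $P_T'=P_T+\ip\cdot{\eta_T}\eta_T$.

Split $u\in\cQ$ by the cutoff $\zeta(3z/T)$, whose commutator with $P_T'$ is $O(1/T)$ from $\cQ$ to $\cQ^*$. On the inner piece $P_T'$ acts as $P$, and on the outer piece as a translate of $\cP'$. It follows that, for large $T$,
\begin{equation}\label{gap}
\norm{P_T'u}\ge c\norm u\quad\text{if }u\perp\cK\text{ in }\cQ .
\end{equation}
Also $\norm{P_T'\psi}\le Ce^{-\kappa_0T}\norm\psi$ for $\psi\in\cK$.

Lemma \ref{schur} with $M_0=0$ now gives a potential $B_1=B(M)$ with $M=O(e^{-\kappa_0T})$ such that
\begin{equation}\label{K1}
\cK_1:=\ker(P_T'+B_1)=(1+O(e^{-\kappa_0T}))\cK .
\end{equation}
The map $M\mapsto B(M)|_{\cK_1}$ has a uniformly bounded inverse. In case (1), we let $V_T$ be the potential of $P_T+B_1$, which is admissible, and pass to Step 5.

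\emph{Step 3: a lower bound.} In case (2), let $\phi_T=(1-\zeta(z-z_0))\phi(z-T,\omega)$, extended by zero to $r\le r_0$. Then $(P_T+B_1)\phi_T=O(e^{-\kappa_*T})$.

For $\psi\in\cK_1$ we have $(P_T+B_1)\psi=-\ip\psi{\eta_T}\eta_T$. Pairing with $\phi_T$ gives $\ip\psi{\eta_T}=O(e^{-\kappa_*T})\norm\psi$. The function $\phi_T$ is asymptotically orthogonal to $\cK_1$. So on $\cL=\cK_1\oplus\R\phi_T$ we have
\begin{equation}\label{approx}
\norm{(P_T+B_1)u}\le Ce^{-\kappa_*T}\norm u .
\end{equation}

Fix a closed ball $\mathcal O\subset(-2,-1)\times\Sp$ on which $\phi\ne0$, and let $\mathcal O_T$ be its translate by $T$. Fix a nonzero $\chi\ge0$ in $C_0^\infty(\mathcal O)$, with translate $\chi_T$. We claim that
\begin{equation}\label{lower}
\ip{\chi_Tu}u\ge ce^{-2\kappa_JT}\norm u^2,\qquad u\in\cL .
\end{equation}

Let $\psi\in\cK_1$. On $z_0\le z\le T$ it is the sum of
$$
\psi^\downarrow=\tfrac12(\psi-L^{-1/2}\partial_z\psi)=\sum_ja_je^{-\kappa_jz}Y_j
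$$
and a combination of the functions $e^{\kappa_jz}Y_j$. By \eqref{K1} and the choice of $J$, we have $\sum_{j\le J}|a_j|\ge c\norm\psi$. The terms with $j>J$ have total norm $O(e^{-\kappa_{J+1}T})\norm\psi$ in $H^1(T-2\le z\le T)$.

Translate by $-T$, and let $\theta(z)=\zeta(z+2)$. The function $\psi-\theta\psi^\downarrow$ extends, through its expansion, to an element of $H^1$ on the whole cylinder. It satisfies
$$
\cP'(\psi-\theta\psi^\downarrow)=[\partial_z^2,\theta]\psi^\downarrow .
$$
Hence $\psi=E\psi^\downarrow$ on $z\ge-2$, where $E=\theta+(\cP')^{-1}[\partial_z^2,\theta]$ is independent of $T$. In $L^2(\mathcal O)$ this gives
$$
\psi=\sum_{j\le J}a_je^{-\kappa_jT}E(e^{-\kappa_jz}Y_j)+O(e^{-\kappa_{J+1}T})\norm\psi .
$$
The functions $E(e^{-\kappa_jz}Y_j)$, $j\le J$, and $\phi$ solve $(-\partial_z^2+L)u=0$ for $z<0$. Their behavior as $z\to-\infty$ shows that they are linearly independent. By unique continuation they remain so on $\{\chi>0\}$. This proves \eqref{lower}.

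\emph{Step 4: adding the new null vector.} Let $M$ be a symmetric form on $\cL$. By \eqref{lower} there is $u\in\cL$, depending linearly on $M$, with
$$
\ip{\chi_Tu}{u'}=M(\phi_T,u')\quad(u'\in\cL),\qquad\norm u\le Ce^{2\kappa_JT}\norm M .
$$
The form of the potential $r^{-2}\chi_Tu/\phi_T$ agrees with $M$ on $\R\phi_T\times\cL$. Add a potential from the range of $B$ to obtain agreement on $\cK_1\times\cK_1$ too. This does not affect the other entries, since $\phi_T=0$ for $r\le r_0$.

We obtain a linear map $\tilde B$ into smooth compactly supported potentials, with $\tilde B(M)|_\cL=M$. By interior regularity near $\mathcal O_T$, its norm is $O(e^{2\kappa_JT})$, both into forms on $\cQ$ and for each seminorm $|\cdot|_{\mu,j}$.

By \eqref{gap}, $P_T+B_1$ is bounded below on a subspace of codimension at most $n+1$. In view of \eqref{approx} and $\kappa_*>5\kappa_J$, Lemma \ref{schur} applies with $\tilde B$ and $M_0=0$. It gives $M=O(e^{-\kappa_*T})$ such that
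$$
-\Delta+V_T:=P_T+B_1+\tilde B(M)
$$
has the null space $(1+O(e^{-3\kappa_JT}))\cL$.

Under this identification with $\cL$, the map $M'\mapsto\tilde B(M')|_{\cK(V_T)}$ is $1+O(e^{-\kappa_JT})$. It is therefore onto, so $V_T$ is admissible.

\emph{Step 5: estimates in $L^2(\R^d)$.} In both cases $|V_T-V|_{\mu,j}\to0$. Each $\psi\in\cK$ has been continued, linearly, to some $\psi_T\in\cK(V_T)$ with $\norm{\psi_T-\psi}=O(e^{-\kappa_0T})$.

For a fixed $z_1$, the potential $V_T$ is homogeneous on $z\ge T+z_1$. There $\psi$ and $\psi_T$ are sums of decaying exponentials, of size $O(e^{-\kappa_0z})$ on the cylinder. On $z\le T+z_1$, the passage from $\cQ$ to $\jx^{-\varsigma}L^2(\R^d)$ costs a factor $Ce^{(1+\varsigma)T}$. Hence
$$
\norm{\jx^\varsigma(\psi_T-\psi)}_{L^2(\R^d)}\le Ce^{(1+\varsigma-\kappa_0)T}\to0,\qquad\tl(\psi_T)=O(1).
$$
Orthonormalization in $L^2(\R^d)$ gives $\iota_T$.

In case (2), the new null vector is $\phi_T+O(e^{-3\kappa_0T})$ in $\cQ$. Its norm in $L^2(\R^d)$ is comparable to $e^T$, and it tends to zero locally. By Step 1, the value of $|\tl|$ on it is comparable to $e^{\kappa_0T}$. Orthogonalize it against $\iota_T\cK$, normalize it, and choose its sign. Since $\kappa_0>1$, the resulting vector $\phi^T$ satisfies $\tl(\phi^T)\to+\infty$. \qed

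\begin{thebibliography}{99}

\bibitem{Al} J. H. Albert, \emph{Genericity of simple eigenvalues for elliptic PDE's}, Proc. Amer. Math. Soc. \textbf{48} (1975), 413--418.

\bibitem{BY} A. Belovs, D. Yolcu, \emph{One-way ticket to Las Vegas and the quantum adversary}, arXiv:2301.02003.

\bibitem{CZKM} J. I. Cirac, P. Zoller, H. J. Kimble, H. Mabuchi, \emph{Quantum state transfer and entanglement distribution among distant nodes in a quantum network}, Phys. Rev. Lett. \textbf{78} (1997), 3221--3224.

\bibitem{CdV} Y. Colin de Verdi\`ere, \emph{Sur une hypoth\`ese de transversalit\'e d'Arnold}, Comment. Math. Helv. \textbf{63} (1988), 184--193.

\bibitem{De} J. Derezi\'nski, \emph{Asymptotic completeness of long-range $N$-body quantum systems}, Ann. of Math. \textbf{138} (1993), 427--476.

\bibitem{DG1} J. Derezi\'nski, C. G\'erard, \emph{Scattering theory of classical and quantum $N$-particle systems}, Springer, Berlin, 1997.

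\bibitem{DG2} J. Derezi\'nski, C. G\'erard, \emph{Long-range scattering in the position representation}, J. Math. Phys. \textbf{38} (1997), 3925--3942.

\bibitem{En} V. Enss, \emph{Long-range scattering of two- and three-body quantum systems}, Journ\'ees \'Equations aux d\'eriv\'ees partielles (1989), 1--31.

\bibitem{Ge} C. G\'erard, \emph{Asymptotic completeness for 3-particle long-range systems}, Invent. Math. \textbf{114} (1993), 333--397.

\bibitem{Gr} G. M. Graf, \emph{Asymptotic completeness for $N$-body short-range quantum systems: a new proof}, Comm. Math. Phys. \textbf{132} (1990), 73--101.

\bibitem{LMRSS} T. Lee, R. Mittal, B. Reichardt, R. \v Spalek, M. Szegedy, \emph{Quantum query complexity of state conversion}, Proc. 52nd IEEE FOCS (2011), 344--353.

\bibitem{Mil} W. E. Milne, \emph{The numerical determination of characteristic numbers}, Phys. Rev. \textbf{35} (1930), 863--867.

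\bibitem{Miz} H. Mizutani, \emph{Strichartz estimates for Schr\"odinger equations with slowly decaying potentials}, J. Funct. Anal. \textbf{279} (2020); arXiv:1808.06987.

\bibitem{Na} S. Nakamura, \emph{Low energy asymptotics for Schr\"odinger operators with slowly decreasing potentials}, Comm. Math. Phys. \textbf{161} (1994), 63--76.

\bibitem{Pe} D. B. Pearson, \emph{Singular continuous measures in scattering theory}, Comm. Math. Phys. \textbf{60} (1978), 13--36.

\bibitem{SS} I. M. Sigal, A. Soffer, \emph{The $N$-particle scattering problem: asymptotic completeness for short-range systems}, Ann. of Math. \textbf{126} (1987), 35--108.

\bibitem{Si} B. Simon, \emph{Semiclassical analysis of low lying eigenvalues, I}, Ann. Inst. H. Poincar\'e Sect. A \textbf{38} (1983), 295--308.

\bibitem{Sk1} E. Skibsted, \emph{Long-range scattering of three-body quantum systems: asymptotic completeness}, Invent. Math. \textbf{151} (2003), 65--99.

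\bibitem{Sk2} E. Skibsted, \emph{Stationary scattering theory, the $N$-body long-range case}, arXiv:2111.13077.

\bibitem{Sk3} E. Skibsted, \emph{Green functions and completeness; the $3$-body problem revisited}, arXiv:2205.15028.

\bibitem{Wa} X. P. Wang, \emph{On the three-body long-range scattering problems}, Lett. Math. Phys. \textbf{25} (1992), 267--276.

\bibitem{Ya} D. Yafaev, \emph{New channels of scattering for three-body quantum systems with long-range potentials}, Duke Math. J. \textbf{82} (1996), 553--584.

\end{thebibliography}

\end{document}
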